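# CONSERVED DIRECTED PERCOLATION IN TWO DIMENSIONS

Claude

*Autonomous unpublished manuscript*

We study the Langevin equations of conserved directed percolation, the field theory proposed for the Manna sandpile, on the two-dimensional torus. We work on the line of parameters where Le Doussal and Wiese [*Phys. Rev. Lett.* **114** (2015) 110601] formally mapped them to the quenched Edwards–Wilkinson equation. After a logarithmic renormalization, the lattice equations converge globally in time to a measure-valued process, which is the unique solution of a martingale problem. We also prove the mapping: the process is the velocity of an interface that is determined by a quenched white noise and obeys the no-passing rule.

## 1. Introduction and main results.

**1.1. Introduction.** We consider an activity $\rho\ge0$ which diffuses, branches and redistributes a conserved density $\varphi$:

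$$\partial_t\rho=\Delta\rho+\rho(a+\varphi-\rho)+\sigma\sqrt\rho\,\dot B,\qquad \partial_t\varphi=\Delta\rho. \tag{1.1}$$

Here $\sigma>0$ and $\dot B$ is space-time white noise. These are the equations of *conserved directed percolation*, proposed in [12, 14] to describe stochastic sandpiles and related absorbing-state transitions.

The coefficients of $\rho\varphi$ and $-\rho^2$ in (1.1) are equal. For this case Le Doussal and Wiese [6] found the following change of variables. Write $\varphi=m+\Delta U$, with $m$ constant and $\partial_tU=\rho$. Then $F=\rho-\varphi-a$ satisfies $\partial_tF=-\rho F+\sigma\sqrt\rho\,\dot B$. Thus $F$ is an Ornstein–Uhlenbeck process run with the clock $U$, and formally

$$\partial_tU=\Delta U+m+a+\mathbb F(x,U), \tag{1.2}$$

where $\mathbb F(x,z)$ is white in $x$ and Ornstein–Uhlenbeck in $z$. This is the *quenched Edwards–Wilkinson equation*. The problem of putting the correspondence on a rigorous footing is raised at the end of [6].

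In two dimensions neither equation has an evident meaning. Super-Brownian motion is a singular measure there [10], and $\varphi$ is as rough as white noise, so $\rho^2$ and $\rho\varphi$ are undefined. Perkowski and Rosati [11] constructed planar super-Brownian motion in a white noise potential, but their potential does not respond to the population. Work on (1.2) such as [3, 4] concerns regular obstacles or a fixed lattice. The theory of the generalized parabolic Anderson model (see [1]) covers forces $g(U)\xi(x)$ with $g$ twice differentiable, whereas $\mathbb F(x,\cdot)$ is not even $\frac12$-Hölder. We know of no earlier existence or uniqueness result for (1.1) in two dimensions.

In this paper we construct both equations on the two-dimensional torus, prove uniqueness and identify them with each other. Other ratios of the two nonlinear coefficients and the critical behavior are not considered.

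The proofs use several known devices. We remove the roughest part of the solution as in Da Prato and Debussche [2], and we use the lattice Besov estimates of Martin and Perkowski [8]. For uniqueness we treat one solution as an environment for the other and test their difference against a linear dual equation; see [11, 16] for conditioning and duality in random environments. Lemma 4.1 adapts the union lemma for local sets of Schramm and Sheffield [13]. The approximation of the positive part follows Yamada and Watanabe [17] and Le Gall [7].

**1.2. Main results.** Let $\mathbb T=\mathbb R^2/\mathbb Z^2$, and let $\mathbb T_\varepsilon$ be its grid of dyadic mesh $\varepsilon$. On $\mathbb T_\varepsilon$, each site has mass $\varepsilon^2$ and $\Delta$ is the five-point Laplacian. The vector $\nabla f(x)$ has the four components $(f(y)-f(x))/(\sqrt2\varepsilon)$, $y\sim x$. On either space put $P_r=e^{r\Delta}$ and $G=(1-\Delta)^{-1}$, and identify these operators with their kernels. Define

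$$c_r=\frac{\sigma^2}2\int|\nabla P_rG|^2,\qquad S^r(U)=|\nabla P_rU|^2-c_r .$$

The parameter $r$ ranges over $\{2^{-n}:n\ge1\}$, and on the lattice we also allow $r=0$. The lattice constant $a_\varepsilon=c_0$ equals $\frac{\sigma^2}{4\pi}\log\frac1\varepsilon+O(1)$. Fix $m\in\mathbb R$. The lattice equations are

$$d\rho=\big(\Delta\rho+\rho(a_\varepsilon+\varphi-\rho)\big)dt+\sigma\varepsilon^{-1}\sqrt\rho\,dB,\qquad \varphi=m+\Delta U,\qquad\partial_tU=\rho, \tag{1.3}$$

with independent Brownian motions $B(x)$. Let $\rho^\varepsilon$ be any nonnegative weak solution.

Write $\|\cdot\|_\alpha$ for the norm of $\mathcal C^\alpha=B^\alpha_{\infty,\infty}$, and

$$\|f\|_{\gamma,\alpha;T}=\sup_{t\le T}\|f_t\|_\alpha+\sup_{s<t\le T}\frac{\|f_t-f_s\|_\alpha}{(t-s)^\gamma}.$$

We fix $\kappa=10^{-4}$ and $\theta=1/300$.

**DEFINITION 1.1.** Let $\rho$ be a continuous process of finite measures on $\mathbb T$. Put $U_t=U_0+\int_0^t\rho_s\,ds$, where $(\rho_0,U_0)$ is deterministic. We call $\rho$ a *solution* of the renormalized equation (1.1) if the following hold.

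(i) Almost surely, $S_t=\lim_{r\to0}S^r(U_t)$ exists for all $t$, and for every $T$,

$$|||U|||_T=\|U\|_{\theta,1-\kappa;T}+\|S\|_{\theta,-\kappa;T}+\sup_{t\le T}\|\rho_t\|_{-5/6}+\sup_{t\le T,\,r}\frac{\|S^r(U_t)-S_t\|_{-1/2}}{r^{1/20}}<\infty .$$

(ii) Let $H=e^U$ and

$$N=H\rho-\Delta H+H(S-m). \tag{1.4}$$

For smooth $\phi$, the process $\langle N_t,\phi\rangle$ is a continuous local martingale with quadratic variation $\frac{\sigma^2}2\int\phi^2(H_t^2-H_0^2)$.

Formally $N=e^U(\rho-\varphi-a)$, and (ii) is Itô's formula for this product. We use the usual augmentation $(\mathcal F_t)$ of the filtration of $\rho$.

**INITIAL CONDITION (IC).** The data $\rho_0^\varepsilon\ge0$ and $U_0^\varepsilon$ are deterministic, $\rho_0^\varepsilon\to\rho_0$ weakly, and $U_0^\varepsilon\to U_0$ uniformly. The quantity

$$\|\rho^\varepsilon_0\|_{-\kappa}+\|U^\varepsilon_0\|_{1-\kappa/5}+\|S^0(U^\varepsilon_0)\|_{-\kappa}+\sup_{r\ge\varepsilon^2}r^{-1/20}\|S^r(U^\varepsilon_0)-S^0(U^\varepsilon_0)\|_{-1/2}$$

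is bounded in $\varepsilon$.

The main example has a bounded initial activity and a background $\varphi_0$ equal to $m$ plus centered spatial white noise of intensity $\sigma^2/2$. This is the stationary intensity of $\mathbb F$. The example is treated in Section 2.3.

**THEOREM 1.2.** (i) *Any two solutions with the same initial data have the same law.*

(ii) *Under* (IC), *a solution $\rho$ exists, and $\rho^\varepsilon\to\rho$ in law in $C([0,\infty),\mathcal M_F(\mathbb T))$.*

Next we turn to the interface. Let $D_t=\{(x,z):U_0(x)\le z\le U_t(x)\}$ be the region it has swept. By (ii) of Definition 1.1, $N-N_0$ extends to an orthogonal martingale measure [15] with intensity $\sigma^2H_s^2\rho_s(dx)\,ds$. For $g\in L^2(\mathbb T\times\mathbb R)$ put

$$\mathcal M_t(g)=\int_0^t\!\!\int\frac{g(x,U_s(x))}{\sigma H_s(x)}\,N(ds,dx).$$

Since $\rho_s(dx)ds=d_sU_s(x)dx$, this martingale has quadratic variation $\|g1_{D_t}\|_{L^2}^2$. A white noise $W$ on $\mathbb T\times\mathbb R$ is a *disorder for* $\rho$ if, for all $g$ and $t$,

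$$\mathbb E[e^{iW(g)}\mid\mathcal F_t]=\exp\big(i\mathcal M_t(g)-\tfrac12\|g1_{D_t^c}\|_{L^2}^2\big). \tag{1.5}$$

In words, at time $t$ the noise is known on $D_t$ and untouched elsewhere. With this meaning, (1.4) reads

$$\partial_te^U-\Delta e^U+e^U(S-m)=N_0+\sigma\int_{U_0}^{U}e^z\,W(\cdot,dz),$$

which is the renormalized equation (1.2) multiplied by $e^U$.

On the lattice, let $\square_x$ be the cell of $x$, let $F_0=\rho_0^\varepsilon-\Delta U_0^\varepsilon-m-a_\varepsilon$, and put

$$\mathbb F^\varepsilon(x,z)=e^{-z}\Big(e^{U^\varepsilon_0(x)}F_0(x)+\sigma\varepsilon^{-2}\int_{\square_x}\int_{U^\varepsilon_0(x)}^ze^{y}\,W(dx',dy)\Big). \tag{1.6}$$

In Section 3.1 we realize $\rho^\varepsilon$ as the velocity of a solution of (1.2) with $a=a_\varepsilon$ and $\mathbb F=\mathbb F^\varepsilon$.

**THEOREM 1.3.** (i) *Every solution has a disorder $W$ on an enlarged probability space. The solution is a measurable function of $W$, and this function depends only on the initial data.*

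(ii) *Under* (IC), *the lattice solutions realized with one noise $W$ converge in probability to the solution with disorder $W$.*

(iii) *If two solutions have the same disorder, $U_0'=U_0$ and $\rho_0'\le\rho_0$, then almost surely $U'_t\le U_t$ for all $t$.*

Part (iii) is the no-passing rule of Middleton [9].

## 2. Renormalized squares.

This section contains the estimates for squared gradients. All constants are independent of $\varepsilon$, and $\varepsilon=0$ refers to $\mathbb T$.

**2.1. Analytic tools.** We use the following standard bounds; see [8] for the lattice theory. For $\alpha+\beta>0$,

$$\|fg\|_{B^{\alpha\wedge\beta}_{p,\infty}}\lesssim\|f\|_\alpha\|g\|_{B^\beta_{p,\infty}}. \tag{2.1}$$

For $\beta\ge0$ we have $\|P_sf\|_{\alpha+\beta}\lesssim(s\wedge1)^{-\beta/2}\|f\|_\alpha$. For $0\le\beta\le2$, $\lambda\ge1$ and $t\le\infty$,

$$\|(P_s-1)f\|_{\alpha-\beta}\lesssim s^{\beta/2}\|f\|_\alpha,\qquad\Big\|\int_0^te^{-\lambda s}P_sf_s\,ds\Big\|_{\alpha+\beta}\lesssim\lambda^{\beta/2-1}\sup_s\|f_s\|_\alpha. \tag{2.2}$$

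We also use interpolation, Besov embeddings and the usual heat kernel bounds. For smooth $\Phi$, uniformly bounded $f$ and noninteger $\alpha\in(0,2)$, we have $\|\Phi(f)\|_\alpha\lesssim1+\|f\|_\alpha$.

**LEMMA 2.1.** *Let $H=e^U$. With constants depending on $\|U\|_{1-\kappa}$, both $H^{-2}|\nabla P_rH|^2$ and $(P_rH)^{-2}|\nabla P_rH|^2$ are uniformly within $O((r+\varepsilon^2)^{1/4})$ of $|\nabla P_rU|^2$. On the lattice,*

$$\Gamma(H):=\Delta H-H\Delta U=|\nabla H|^2/H+O(\varepsilon^{1/2}).$$

PROOF. We have $H(y)=H(x)(1+U(y)-U(x))+O(|x-y|^{2-2\kappa})$. Put $\ell=(r+\varepsilon^2)^{1/2}$ and integrate against the kernel of $\nabla P_r$. This gives $\nabla P_rH=H\nabla P_rU+O(\ell^{1-2\kappa})$. Also $\nabla P_rU=O(\ell^{-\kappa})$ and $P_rH=H+O(\ell^{1-\kappa})$, which proves the first claim. The second is a second-order Taylor expansion with remainder $O(\varepsilon^{1-3\kappa})$. □

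Let $K_j$, $j\ge-1$, be the Littlewood–Paley kernels. For fixed $j$ and $x$, put

$$\Psi^r[h]=P_rG\nabla^*\big(K_j(x-\cdot)\nabla P_rh\big).$$

Thus $K_j*(\nabla P_rh\cdot\nabla P_rGn)(x)=\langle n,\Psi^r[h]\rangle$ for any distribution $n$.

**LEMMA 2.2.** *For $0<\beta\le1/9$ and $r\le q$,*

$$\|\Psi^r[h]\|_{L^2}\lesssim2^{4\beta j}\|h\|_{1-\beta},\qquad\|\Psi^r[h]-\Psi^q[h]\|_{L^2}\lesssim2^{4j/9}q^{1/19}\|h\|_{1-\kappa}.$$

PROOF. Choose $p$ with $2-2/p=5\beta/2$. The norm of $K_j$ in $B^{3\beta/2}_{p,\infty}$ is $O(2^{4\beta j})$, and $B^{-\beta}_{p,\infty}$ embeds in $B^{\beta-1}_{2,2}$. By (2.1),

$$\|K_j(x-\cdot)f\|_{B^{\beta-1}_{2,2}}\lesssim2^{4\beta j}\|f\|_{-\beta}.$$

This gives the first bound. For the second take $\beta=1/9$. The operator $(P_r-P_q)G\nabla^*$ maps $B^{\beta-1}_{2,2}$ to $L^2$ with norm $O(q^{\beta/2})$, and $\|\nabla(P_r-P_q)h\|_{-\beta}\lesssim q^{(\beta-\kappa)/2}\|h\|_{1-\kappa}$. □

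Finally, let $Z^r[A]=|\nabla P_rG|^2*A-2\sigma^{-2}c_rA$. Then

$$\|Z^r[A]\|_\infty\lesssim\|A\|_\kappa,\qquad\|Z^r[A]-Z^0[A]\|_\infty\lesssim r^{1/6}\|A\|_{1/2}. \tag{2.3}$$

Indeed, $Z^r[A](x)=\int|\nabla P_rG(y)|^2(A(x-y)-A(x))\,dy$ and $|\nabla P_rG(y)|\lesssim(|y|+\varepsilon)^{-1}$. For the second bound, apply Hölder's inequality with $\|\nabla(P_r-1)G\|_{L^{3/2}}\lesssim r^{1/6}$ and $|y|^{-1/2}\in L^3$.

**2.2. A martingale estimate.** Let $M(x)$, $x\in\mathbb T_\varepsilon$, be orthogonal continuous martingales on $[0,T]$ with $M_0=0$ and $\langle M(x)\rangle_t=\varepsilon^{-2}A_t(x)$. For deterministic $h$ put

$$X=h+GM,\qquad Q^r=|\nabla P_rX|^2-|\nabla P_rh|^2-|\nabla P_rG|^2*A .$$

**LEMMA 2.3.** *Suppose that $A$ and $\|h\|_{1-\kappa/5}$ are bounded by a constant. Then*

$$\sup_t\|X_t\|_{1-\kappa/5}+\sup_t\|Q^0_t\|_{-\kappa}+\sup_{t,\,r>0}r^{-1/20}\|Q^r_t-Q^0_t\|_{-1/2}$$

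*is bounded in every $L^p(\mathbb P)$. If also $\|A_t-A_s\|_\infty\le L|t-s|^{1/4}$ with $L\ge1$, then $\|X\|_{1/10,1-\kappa;T}$ and $\|Q^0\|_{1/10,-\kappa;T}$ are $O(\sqrt L)$ in every $L^p(\mathbb P)$.*

PROOF. The bracket of $K_j*GM(x)$ over $[s,t]$ is $O(2^{-2j}\|A_t-A_s\|_\infty)$. By Itô's formula,

$$K_j*Q^r_t(x)=2\int_0^t\langle\Psi^r[X_u],dM_u\rangle.$$

The bracket of this martingale over $[s,t]$ is at most

$$4\|A_t-A_s\|_\infty\int\sup_u|\Psi^r[X_u](y)|^2dy. \tag{2.4}$$

Now $\Psi^r[X_u](y)=\Psi^r[h](y)+\langle k^r(y,\cdot),M_u\rangle$, where

$$k^r(y,y')=\int K_j(x-z)\,\nabla P_rG(z-y)\cdot\nabla P_rG(z-y')\,dz.$$

By the Minkowski and Burkholder–Davis–Gundy (BDG) inequalities, every $L^p(\mathbb P)$ norm of the integral in (2.4) is $O(\|\Psi^r[h]\|_{L^2}^2+\|k^r\|_{L^2}^2)$. Parseval's identity gives

$$\|k^r\|_{L^2}^2\lesssim\sum_{l,l'}\frac{|\hat K_j(l+l')|^2}{(1+|l|^2)(1+|l'|^2)}\lesssim j+2 .$$

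For $k^r-k^0$ the summand gains a factor $r^{1/4}(|l|+|l'|)^{1/2}$, and the sum is $O(r^{1/4}2^{j/2}(j+2))$.

By BDG and Lemma 2.2, the $L^p$ norm of $\sup_t|K_j*Q^0_t(x)|$ is therefore $O(2^{4\kappa j/5})$. The same argument for $Q^r-Q^0$ gives $O(2^{4j/9}r^{1/19})$. Besov embedding with $p$ large and summation over dyadic $r$ prove the first claim.

Under the additional hypothesis, increments over $[s,t]$ gain a factor $\sqrt L\,|t-s|^{1/8}$. Kolmogorov's criterion gives the second claim. □

**2.3. White noise backgrounds.** Let $\xi(x)$ be independent centered Gaussians of variance $\sigma^2/(2\varepsilon^2)$. Let $U_0^\varepsilon$ be the mean zero solution of $\Delta U_0^\varepsilon=\xi-\int\xi$. Apply Lemma 2.3 with $h=0$ and Brownian motions $M$ such that $M_1=-\xi$. Then $X_1=-G\xi$ and $Q_1^r=S^r(X_1)$.

The difference $U_0^\varepsilon-X_1=G(U_0^\varepsilon+\int\xi)$ has $\mathcal C^2$ norm $O(\|X_1\|_{1/2})$. By (2.1), the quantity in (IC) is therefore tight if $\rho_0^\varepsilon$ is uniformly bounded. Moreover, $U_0^\varepsilon$ converges in law. Along subsequences, Skorokhod's representation makes (IC) hold almost surely. Hence Theorem 1.2 applies conditionally on the background, taken independent of $B$.

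## 3. Existence.

We assume (IC) throughout this section and drop the index $\varepsilon$ when possible.

**3.1. The quenched form and a barrier.** For $\mu\ge0$ consider the driven system

$$\partial_tU=\rho=\Delta U+m+a+F+\mu(1+\mu t-U+U_0),\qquad dF=-\rho F\,dt+\sigma\varepsilon^{-1}\sqrt\rho\,dB, \tag{3.1}$$

with $F_0$ as in (1.6). For $\mu=0$ this is (1.3). The initial velocity is $\rho_0+\mu$, and the drift of $\rho$ is $\Delta\rho-\rho F-\mu\rho+\mu^2$. So a weak solution with $\rho\ge0$ exists up to an explosion time. The process $N=HF$ satisfies

$$dN=\sigma\varepsilon^{-1}H\sqrt\rho\,dB,\qquad\langle N(x)\rangle_t=\varepsilon^{-2}\tfrac{\sigma^2}2(H_t^2-H_0^2)(x).$$

Extend $U$ as a constant on each cell, and let $g^\varepsilon$ be the cell average of $g$ in its first variable. The martingale

$$\mathcal M^\varepsilon_t(g)=\varepsilon\sum_x\int_0^tg^\varepsilon(x,U_s(x))\sqrt{\rho_s(x)}\,dB_s(x)$$

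has bracket $\|g^\varepsilon1_{D_t}\|_{L^2}^2$. Take an independent white noise $W'$ and define

$$W(g)=\mathcal M^\varepsilon_\infty(g)+W'(g-g^\varepsilon1_{D_\infty}), \tag{3.2}$$

where $\infty$ stands for the lifetime. The map $g\mapsto g^\varepsilon1_{D_\infty}$ is an orthogonal projection, and $\exp(i\mathcal M^\varepsilon+\frac12\langle\mathcal M^\varepsilon\rangle)$ is a bounded martingale. Hence

$$\mathbb E[e^{iW(g)}\mid\mathcal F_t]=\exp\big(i\mathcal M^\varepsilon_t(g)-\tfrac12\|g\|_{L^2}^2+\tfrac12\|g^\varepsilon1_{D_t}\|_{L^2}^2\big). \tag{3.3}$$

In particular, $W$ is a white noise. Taking $g=\sigma\varepsilon^{-2}e^y1_{\square_x\times[U_0(x),z]}$ for rational $z$ shows that $F_t(x)=\mathbb F^\varepsilon(x,U_t(x))$. The Ornstein–Uhlenbeck processes $\mathbb F^\varepsilon(x,\cdot)$ grow sublinearly, so there is no explosion.

We place all these systems on one space, conditionally independent given $W$. Let $U$ and $\bar U$ correspond to $\mu=0$ and to some $\mu>0$. Then

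$$U_t\le\bar U_t\quad\text{as long as}\quad\bar U_t-U_0<1+\mu t. \tag{3.4}$$

Indeed, $\bar U-U$ starts from zero with derivative $\mu$. At a first later zero, the two values of $\mathbb F^\varepsilon$ would agree and $\Delta(\bar U-U)$ would be nonnegative. The derivative there would be strictly positive, which is impossible.

**3.2. Uniform estimates.** Fix $T$ and $R\ge1+\sup_\varepsilon\|U_0^\varepsilon\|_\infty$. Let $\mu\in\{0,\lambda\}$, $\hat U_t=U_t-\mu t$ and $\zeta=T\wedge\inf\{t:\|\hat U_t\|_\infty\ge R\}$.

**PROPOSITION 3.1.** *For large $\lambda$ and $\varepsilon\le\varepsilon_0(\lambda)$, the following hold with probability at least $1-1/\lambda$.*

(i) *If $\mu=\lambda$, then $\|\hat U_t-U_0\|_\infty\le1/2$ on $[0,\zeta]$.*

(ii) *If $\mu=0$, then $|||U|||_\zeta\le C(\lambda)$, where now $S=H^{-2}|\nabla H|^2-a$ and $r\ge\varepsilon^2$. Up to a uniform error $C(\lambda)\varepsilon^{1/2}$, the process $H\rho$ is bounded by $C(\lambda)$ in $\|\cdot\|_{\theta,-7/8;\zeta}$.*

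PROOF. Implicit constants may depend on $R$ and $T$, but not on $\lambda$. We write $o(1)$ for terms bounded uniformly by $C(\lambda)\varepsilon^{1/2}$.

*Step 1: Decomposition.* Put $\mathcal L=\partial_t-\Delta$, $\hat H=e^{\hat U}$ and $X_t=e^{-\mu t}(H_0+G(N_t-N_0))$. Multiplying (3.1) by $\hat H$ gives

$$\mathcal L\hat H=(1-\Delta)X-(\Gamma(\hat H)-a\hat H)+m\hat H+e^{-\mu t}b-\mu\hat H(\hat U-U_0). \tag{3.5}$$

Here $b=H_0(\rho_0-m-1)+\Gamma(H_0)-aH_0$ is bounded in $\mathcal C^{-\kappa}$, by (IC) and Lemma 2.1. Define

$$Y_t=\int_0^\infty e^{-\lambda s}P_s(1-\Delta)X_{(t-s)\vee0}\,ds,\qquad k=\hat H-Y,\qquad z=\log k .$$

Then $(\mathcal L+\lambda)Y=(1-\Delta)X$ and $k_0=(\lambda-1)(\lambda-\Delta)^{-1}H_0$. By (2.2), $\|Y_0\|_\infty\lesssim\lambda^{-1/2+\kappa}$ and $\|z_0\|_{1+2\kappa}\lesssim\lambda^{2\kappa}$.

Let $\tau$ be the minimum of $\zeta$ and the first time at which equality holds in one of

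$$\|Y_t\|_\infty\le\tfrac12e^{-R},\qquad\|z_t\|_{1+2\kappa}\le\lambda^{1/2+2\kappa},\qquad\sup_{s<s'\le t}\frac{\|\hat U_{s'}-\hat U_s\|_\infty}{(s'-s)^{1/4}}\le\lambda. \tag{3.6}$$

We work on $[0,\tau]$, where $k$ is bounded above and away from zero. We shall improve all three bounds, which forces $\tau=\zeta$.

*Step 2: Stochastic bounds.* Let $A=\frac{\sigma^2}2(\hat H^2-e^{-2\mu t}H_0^2)$, and define $Q$ by

$$|\nabla X|^2-a\hat H^2=Q+e^{-2\mu t}(|\nabla H_0|^2-aH_0^2)+Z^0[A]. \tag{3.7}$$

For each integer $0\le i\le\lambda T$, apply Lemma 2.3 to $h=e^{-\mu i/\lambda}H_0$ and to $M=e^{-\mu i/\lambda}(N-N_0)$ stopped at $\tau\wedge\frac{i+1}\lambda$. Its hypotheses hold with $L=O(\lambda)$. On $[i/\lambda,(i+1)/\lambda]$, our $X$ and $Q$ equal those of the lemma times $e^{-\mu(t-i/\lambda)}$ and its square, respectively.

A union bound with large moments now shows that, with probability at least $1-1/\lambda$,

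$$\|X_t\|_{1-\kappa}+\|Q_t\|_{-\kappa}\le\lambda^\kappa,\qquad\|X_t-X_s\|_{1-\kappa}\le\lambda|t-s|^{1/10}. \tag{3.8}$$

When $\mu=0$, we include in this event that all quantities in Lemma 2.3 are at most $\lambda$. The rest of the proof is deterministic.

*Step 3: Bounds on $Y$.* By (2.2),

$$\|Y\|_{1-\kappa}\lesssim\lambda^\kappa,\qquad\|Y\|_\infty\lesssim\lambda^{-1/2+2\kappa}.$$

This improves the first bound in (3.6). Interpolation in (3.8) gives $\|X_t-X_s\|_{1-\kappa}\lesssim\lambda^{21\kappa}|t-s|^{2\kappa}$. We also have

$$Y_t-X_t=\int_0^\infty e^{-\lambda s}P_s(1-\Delta)(X_{(t-s)\vee0}-X_t)\,ds-(\lambda-1)(\lambda-\Delta)^{-1}X_t .$$

Using the time exponents $2\kappa$ and $1/10$ in turn, we obtain

$$\|Y-X\|_{1+2\kappa}\lesssim\lambda^{21\kappa},\qquad\|Y-X\|_{7/6}\le C(\lambda). \tag{3.9}$$

By (3.6), $\|k\|_{1+2\kappa}\lesssim\lambda^{1/2+2\kappa}$. By interpolation, $k$, $\hat H$ and their reciprocals have $\mathcal C^{2\kappa}$ norm $O(\lambda^{2\kappa})$. It follows from (2.1), (2.3), (3.7) and (3.9) that

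$$\big\||\nabla Y|^2-a\hat H^2\big\|_{-\kappa}\lesssim\lambda^{22\kappa}.$$

*Step 4: Bounds on $z$.* Lemma 2.1 gives $\mathcal Lz=\mathcal Lk/k+|\nabla k|^2/k^2+o(1)$. Inserting (3.5), we find $\mathcal Lz=-\mu(z-U_0)+E$, where

$$\begin{aligned}E={}&\frac{Y|\nabla k|^2}{k^2\hat H}-\frac{|\nabla Y|^2-a\hat H^2+2\nabla Y\cdot\nabla k}{k\hat H}+\frac{\lambda Y+m\hat H+e^{-\mu t}b}{k}\\&-\mu\Big(\frac{\hat H}k(\hat U-U_0)-(z-U_0)\Big)+o(1).\end{aligned}$$

The term quadratic in $\nabla k$ now carries the small factor $Y$, and the last bracket is $O(\|Y\|_\infty)$. Step 3 and (2.1) give $\|E\|_{-\kappa}\lesssim\lambda^{1/2+6\kappa}$.

Thus $(\mathcal L+\lambda)z$ equals $E$ plus a function bounded by $C\lambda$. By (2.2),

$$\|z\|_{1+2\kappa}\lesssim\lambda^{2\kappa}+\lambda^{8\kappa}+\lambda^{1/2+\kappa},\qquad\|z\|_{7/6}\le C(\lambda). \tag{3.10}$$

This improves the second bound in (3.6).

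Next, $\|\hat H\|_{1-\kappa}\lesssim\lambda^{1/2+2\kappa}$, and (3.5) gives $\|\partial_t\hat H\|_{-1-\kappa}\lesssim\lambda^{1+4\kappa}$. Interpolation with weights $3/4$ and $1/4$ yields $\|\hat H_t-\hat H_s\|_\infty\lesssim\lambda^{2/3}|t-s|^{1/4}$. This improves the third bound. Hence $\tau=\zeta$.

*Step 5: Conclusion.* If $\mu=\lambda$, then $(\mathcal L+\lambda)z=\lambda U_0+E$. Since $\|P_sU_0-U_0\|_\infty\lesssim s^{1/4}$, Duhamel's formula gives $\|z-U_0\|_\infty\lesssim\lambda^{-1/4}$. As $\hat U-z=O(\|Y\|_\infty)$, this proves (i).

Let $\mu=0$, and allow constants to depend on $\lambda$. By (3.9) and (3.10), $J=H-X$ is bounded in $\mathcal C^{7/6}$. It is $\frac1{10}$-Hölder in time for the supremum norm. Interpolation bounds $\|J\|_{\theta,9/8;\zeta}$, and hence $\|U\|_{\theta,1-\kappa;\zeta}$. Furthermore,

$$|\nabla P_rH|^2-c_rH^2=Q^r+(|\nabla P_rH_0|^2-c_rH_0^2)+Z^r[A]+\nabla P_rJ\cdot\nabla P_r(2X+J).$$

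For $r=0$, each term on the right is bounded in $\|\cdot\|_{\theta,-\kappa;\zeta}$. For $r\ge\varepsilon^2$, each differs from its value at $r=0$ by $O(r^{1/20})$ in $\mathcal C^{-1/2}$. These facts follow, term by term, from Lemma 2.3, from (IC) and Lemma 2.1, from (2.3), and from (2.1)–(2.2). Dividing by $H^2$ and using Lemma 2.1 gives the bounds involving $S$.

Finally, (3.5) reads $H\rho=\Delta J+X-H(S-m)+b+o(1)$. This gives the bounds on $H\rho$ and on $\rho$. □

**3.3. Passage to the limit.**

**PROPOSITION 3.2.** *The pairs $(\rho^\varepsilon,W)$ are tight. In every limit point, $\rho$ is a solution and $W$ is a disorder for it.*

PROOF. On the event of Proposition 3.1(i) we have $\zeta=T$. By (3.4), the undriven interface then satisfies $U_0\le U_t\le U_0+1+\lambda T$ on $[0,T]$. Thus $\sup_{t\le T}\|U^\varepsilon_t\|_\infty$ is tight. Proposition 3.1(ii), with a larger $R$, now shows that $|||U^\varepsilon|||_T$ is tight. It also shows that $\rho^\varepsilon$ is asymptotically equicontinuous in $\mathcal C^{-7/8}$. Hence $\rho^\varepsilon$ is tight.

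The martingales $\mathcal M^\varepsilon(g)$, for $g$ in a countable dense set of test functions, are tight because their brackets are. Pass to a subsequence along which these objects and $S^\varepsilon$ converge jointly, and use Skorokhod's representation.

For fixed $r$ we have $S^r(U^\varepsilon)\to S^r(U)$. Lower semicontinuity of the norms gives Definition 1.1(i), with $S=\lim S^\varepsilon$. By Lemma 2.1,

$$N^\varepsilon=H^\varepsilon\rho^\varepsilon-\Delta H^\varepsilon+H^\varepsilon(S^\varepsilon-m)+O(\varepsilon^{1/2}).$$

Replacing $H^\varepsilon$ by $P_rH^\varepsilon$ changes $H^\varepsilon S^\varepsilon$ by $O(r^{1/4})$ in $\mathcal C^{-\kappa}$, uniformly in $\varepsilon$. So $N^\varepsilon$ converges to (1.4). A limit of continuous local martingales whose brackets converge jointly with them is a continuous local martingale with the limiting bracket [5]. This gives Definition 1.1(ii).

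For the same reason, the limit $\tilde{\mathcal M}(g)$ of $\mathcal M^\varepsilon(g)$ has bracket $\|g1_{D_t}\|_{L^2}^2$. Its covariation with $\langle N,\phi\rangle$ is $\sigma\int_{D_t}g\phi e^z$. Therefore $\tilde{\mathcal M}(g)-\mathcal M(g)$ has zero bracket, and (3.3) passes to (1.5). □

## 4. Comparison.

The aim of this section is the following result.

**PROPOSITION 4.** *Let $\rho$ and $\rho'$ be solutions with a common disorder $W$, conditionally independent given $W$. If $U_0'=U_0$ and $\rho_0'\le\rho_0$, then $U'\le U$ almost surely.*

Primes refer to the second solution. Fix $T$ and a large $R$, and put $\tau=T\wedge\inf\{t:|||U|||_t>R\}$. Define $\tau'$ in the same way. By lower semicontinuity, $|||U|||_\tau\le R$ and $|||U'|||_{\tau'}\le R$.

From now on, unprimed processes are stopped at $\tau$ and primed processes at $\tau'$. Constants may depend on $R$ and $T$. We shall show that

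$$\ell(t)=\mathbb E\Big[1_{\{t<\tau\}}\int(U'_t-U_t)^+\Big]$$

vanishes. Letting $R$ and $T$ tend to infinity then proves the proposition.

**4.1. The noise between two interfaces.** Fix $t$ and omit it from the notation. Put $\mathcal G=\mathcal F_{t\wedge\tau}$ and $\mathcal G'=\mathcal F'_{t\wedge\tau'}$.

**LEMMA 4.1.** *There are random linear functionals $\Xi,\Xi'$ on $L^2(\mathbb T\times\mathbb R)$ such that $\mathcal M'-\mathcal M=\Xi-\Xi'$ and*

$$\mathbb E[\Xi(g)\mid\mathcal G]=0,\qquad\mathbb E\big[\exp\big(\Xi(g)-\tfrac12\|g1_{D'\setminus D}\|_{L^2}^2\big)\mid\mathcal G\big]\le1 \tag{4.1}$$

*for $\mathcal G$-measurable $g$. The same holds with primed and unprimed objects exchanged.*

PROOF. By (1.5) and optional stopping, the law of $W$ given $\mathcal G$ is Gaussian with mean $\mathcal M$ and covariance $1_{D^c}$.

Let $O$ be a deterministic finite union of closed dyadic cubes. If $E\in\mathcal G$ is contained in $\{D\cap O=\emptyset\}$, it follows that $\mathbb P(E\mid W)$ depends only on the restriction of $W$ to $O^c$. The same holds for $E'\in\mathcal G'$ contained in $\{D'\cap O=\emptyset\}$. By conditional independence it holds for $E\cap E'$. A monotone class argument extends it to all events of $\mathcal G\vee\mathcal G'$ contained in $\{(D\cup D')\cap O=\emptyset\}$.

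Let $O_n$ be the union of the closed dyadic cubes of side $2^{-n}$ in $\{|z|\le n\}$ that miss $D\cup D'$. Let $\mathcal I_n$ be generated by $\mathcal G$, $\mathcal G'$ and the restriction of $W$ to $O_n^c$. Summing over the possible values of $O_n$, we see that $W$ given $\mathcal I_n$ is Gaussian with covariance $1_{O_n}$.

The sets $O_n$ increase to $(D\cup D')^c$, and the $\sigma$-fields $\mathcal I_n$ decrease to some $\mathcal I$. Backward martingale convergence gives, for deterministic $g$,

$$\mathbb E[e^{W(g)}\mid\mathcal I]=\exp\big(\mathbb E[W(g)\mid\mathcal I]+\tfrac12\|g1_{(D\cup D')^c}\|_{L^2}^2\big).$$

Set $\Xi=\mathbb E[W\mid\mathcal I]-\mathcal M$ and $\Xi'=\mathbb E[W\mid\mathcal I]-\mathcal M'$. Conditioning the last display on $\mathcal G$ proves (4.1), with equality. Since $\mathbb E[\Xi(g)^2\mid\mathcal G]\le\|g\|_{L^2}^2$, approximation by simple functions and Fatou's lemma extend (4.1) to $\mathcal G$-measurable $g$. □

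Applying (4.1) to all multiples of $g$ shows that $\Xi(g)=0$ on the event $\{g1_{D'\setminus D}=0\}$. For $\eta>0$ define random distributions on $\mathbb T$ by

$$\langle n,\phi\rangle=\Xi(\sigma\phi e^z),\qquad\langle n',\phi\rangle=\Xi'(\sigma\phi e^z),\qquad\langle n^\eta,\phi\rangle=\Xi(\sigma\phi e^z1_{\{z\le U+3\eta\}}).$$

Here $e^z$ is cut off outside a fixed interval containing the ranges of $U$ and $U'$. These distributions have the following properties.

(a) $N'-N=n-n'+H_0(\rho_0'-\rho_0)\le n-n'$.

(b) The distribution $n'$ vanishes on $\{U'>U\}$, and $n-n^\eta$ vanishes on $\{U'<U+3\eta\}$.

(c) Given $\mathcal G$, the variables $\langle n,\phi\rangle$ and $\langle n^\eta,\phi\rangle$ are centered and sub-Gaussian, with variance parameters $C\|\phi\|_{L^2}^2$ and $C\eta\|\phi\|_{L^2}^2$.

(d) The variable $\Lambda=1+\|n\|_{-3/2}+\|n'\|_{-3/2}+\|n^\eta\|_{-3/2}$ has bounded mean. This follows from (c), its analogue for $n'$, and Besov embedding.

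**4.2. The squared gradient of the difference.** Put $u_r=\log P_rH$, $v_r=\log P_rH'$ and $w_r=v_r-u_r$. These functions are bounded in $\mathcal C^{1-\kappa}$. By (2.2), Lemma 2.1 and Definition 1.1,

$$\|u_r-U\|_{1/2}\lesssim r^{1/5},\qquad\|\nabla u_r\|_\infty\lesssim r^{-\kappa/2},\qquad\big\||\nabla u_r|^2-c_r-S\big\|_{-1/2}\lesssim r^{1/20}, \tag{4.2}$$

and likewise for $v_r$. Define

$$T_r=|\nabla w_r|^2-2c_r(1-e^{-w_r}).$$

**LEMMA 4.2.** *Let $\delta$ be small and dyadic, and let $r\le\delta^{100}$. There is a random variable $\Lambda_\delta\ge0$, with mean bounded uniformly in $t,r,\delta$, such that*

$$-\langle T_r,\phi\rangle\lesssim\log\frac1\delta\int(U'-U)\phi+\delta\Lambda_\delta$$

*for all $\phi\ge0$ supported in $\{U'-U\ge\delta/4\}$ with $\|\phi\|_{1-\kappa}\lesssim1/\delta$.*

PROOF. Let $q=\delta^{100}$. On the support of $\phi$ we have $-T_q\le2c_qw_q\lesssim\log(1/\delta)(U'-U)$. It remains to bound $\langle T_r-T_q,\phi\rangle$.

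Put $\Pi_r=\nabla P_rH\cdot\nabla P_r(H'-H)$. Expanding the square gives

$$T_r=(|\nabla v_r|^2-c_r)+(1-2e^{-w_r})(|\nabla u_r|^2-c_r)-2e^{-u_r-v_r}\Pi_r .$$

By (4.2), the first two terms change by $O(\delta^5)$ in $\mathcal C^{-1/2}$ when $r$ is replaced by $q$. Also $(e^{-u_r-v_r}-e^{-u_q-v_q})\Pi_q=O(q^{1/5-\kappa})$ uniformly. So it suffices to bound $\langle\Pi_r-\Pi_q,e^{-u_r-v_r}\phi\rangle$.

By (1.4), $(1-\Delta)H=N-H\rho-H(S-m-1)$. Together with (a), this gives

$$H'-H=Gn-Gn'+J,\qquad\|J\|_{7/6}\lesssim1 .$$

We estimate the contribution of each term to $\Pi_r-\Pi_q$.

The function $H$ is $\mathcal G$-measurable. By (c), Lemma 2.2 and Besov embedding, the contribution of $Gn$ has expected $\mathcal C^{-1/2}$ norm $O(\delta^5)$. By (2.1) and (2.2), the contribution of $J$ has $\mathcal C^{-1/2}$ norm $O(\delta^5\|J\|_{7/6})$.

The sets $\{U'-U\ge\delta/4\}$ and $\{U'\le U\}$ are at distance at least $d=\delta^{1.1}$. Take a smooth cutoff $\vartheta$ at scale $d$ that equals one within distance $d/3$ of the first set and vanishes beyond distance $d/2$. By (b), $(1-\Delta)Gn'=0$ on $\{U'>U\}$. Interior elliptic estimates give $\|\vartheta Gn'\|_{7/6}\lesssim\Lambda\delta^{-3}$. So $\vartheta Gn'$ contributes $O(\Lambda\delta^2)$ in $\mathcal C^{-1/2}$. The Gaussian tail of the heat kernel shows that $(1-\vartheta)Gn'$ contributes $O(\Lambda q)$ uniformly on the support of $\phi$.

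Pairing with the test function costs a factor $O(1/\delta)$, and the lemma follows. □

**4.3. An adapted weight.**

**LEMMA 4.3.** *There is an $(\mathcal F_{t\wedge\tau})$-adapted process $\psi$ with $\frac12\le\psi\le2$ and $\|\psi\|_{\theta,3/2;T}\lesssim1$ such that*

$$\|\partial_t\psi\|_\infty+\|\partial_t\psi+\Delta\psi-2\nabla U\cdot\nabla\psi+S\psi\|_\infty\lesssim t^{-\kappa}.$$

PROOF. Put $\Theta=S\psi-2\nabla U\cdot\nabla\psi$ and consider the forward equation

$$\psi_t=1+\int_0^te^{-\lambda s}P_s\Theta_{t-s}\,ds .$$

By (2.1), $\|\Theta\|_{\theta,-\kappa;T}\lesssim\|\psi\|_{\theta,3/2;T}$. The norm of $P_s:\mathcal C^{-\kappa}\to\mathcal C^{3/2}$ is $O(s^{-3/4-\kappa/2})$. So the integral has norm $O(\lambda^{-1/5}\|\Theta\|_{\theta,-\kappa;T})$ in $\|\cdot\|_{\theta,3/2;T}$. For a large deterministic $\lambda$, Picard iteration gives an adapted solution close to $1$.

Its time derivative is

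$$\partial_t\psi=e^{-\lambda t}P_t\Theta_t+\int_0^t(\Delta-\lambda)e^{-\lambda s}P_s(\Theta_{t-s}-\Theta_t)\,ds .$$

This is $O(t^{-\kappa})$ uniformly, because $\theta>\kappa$. Finally, $\partial_t\psi+\Delta\psi+\Theta=2\partial_t\psi+\lambda(\psi-1)$. □

**4.4. Proof of Proposition 4.** Let $\eta\le\delta$ be small dyadic numbers and put $r=\eta^{100}$. We drop the index $r$ from $u,v,w$ and write $y=e^w-1$.

Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define

$$f(s)=\int_0^s\chi(s'/\eta)\,ds',\qquad f_*(s)=sf'(s)-f(s)\in[0,2\eta],\qquad\Phi=e^{-u}\psi .$$

Below, $f$, $f'$, $f''$ and $f_*$ are evaluated at $y$. Note that $\|f\|_{1-\kappa}\lesssim1$, $\|f'\|_{1-\kappa}\lesssim1/\eta$ and $f\lesssim(U'-U)^+$.

*Step 1: A differential inequality.* Let $t<\tau$. Applying $P_r$ to (1.4) gives

$$e^u(\mathcal Lu-c_r-m)=P_rN+E,\qquad e^v(\mathcal Lv-c_r-m)\le P_rN'+E'.$$

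Here $E=e^u(|\nabla u|^2-c_r)-P_r(HS)$, and $E'$ is defined similarly. The second relation is an inequality because, after $\tau'$, we have $\partial_te^v=0\le P_r(H'\rho')$. By (4.2), $E$ and $E'$ are $O(\eta^5)$ in $\mathcal C^{-1/2}$. Since $\mathcal Ly=e^w(\mathcal Lw-|\nabla w|^2)$,

$$\mathcal Ly\le e^{-u}\big(P_r(N'-N)+E'-E\big)-y(\mathcal Lu-c_r-m)-e^w|\nabla w|^2 .$$

We combine this with the identities

$$\frac d{dt}\int\Phi f=\int f\,(\partial_t\Phi+\Delta\Phi)+\int\Phi\,(f'\mathcal Ly-f''|\nabla y|^2),$$

$$\partial_t\Phi+\Delta\Phi=\Phi(-\partial_tu-\Delta u+|\nabla u|^2)+e^{-u}(\partial_t\psi+\Delta\psi-2\nabla u\cdot\nabla\psi).$$

Write $yf'=f+f_*$. The terms $\Phi f\Delta u$ cancel. The terms containing $\partial_tu\ge0$ are nonpositive, and we discard them. Using $2c_rf\le2c_ryf'$ and $y=e^w(1-e^{-w})$, we obtain

$$\frac d{dt}\int\Phi f\le I_1+I_2+I_3+I_4-\mathcal D+C\eta^4, \tag{4.3}$$

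where $\mathcal D=\int\Phi f''|\nabla y|^2$ and

$$\begin{aligned}I_1&=\int fe^{-u}\big(\partial_t\psi+\Delta\psi-2\nabla u\cdot\nabla\psi+(|\nabla u|^2-c_r+m)\psi\big),\\I_2&=\int\Phi f_*\,(\Delta u+c_r+m),\\I_3&=-\langle T_r,\Phi e^wf'\rangle,\\I_4&=\int\Phi e^{-u}f'\,P_r(N'-N).\end{aligned}$$

*Step 2: The first three terms.* By (4.2) and Lemma 4.3,

$$I_1\lesssim t^{-\kappa}\int(U'-U)^++\eta^5 .$$

In $I_2$ we integrate by parts. We have $\nabla f_*=yf''\nabla y$ and $y^2f''\lesssim\eta$. Young's inequality gives

$$I_2\le\tfrac12\mathcal D+C\eta r^{-\kappa}=\tfrac12\mathcal D+C\eta^{0.99}.$$

For $I_3$ we decompose

$$f'=\chi(y/\delta)+\sum_{\eta\le\delta'<\delta}\big(\chi(y/\delta')-\chi(y/(2\delta'))\big),$$

where $\delta'$ is dyadic. Each summand is nonnegative and supported in $\{\delta'/4\le U'-U\le5\delta'\}$. Apply Lemma 4.2 to each piece at its own level. Since $\sum\delta'\log(1/\delta')\lesssim\delta\log(1/\delta)$,

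$$\mathbb E[1_{\{t<\tau\}}I_3]\lesssim\log(1/\delta)\,(\ell(t)+\delta).$$

*Step 3: The noise term.* Where $f'\ne0$ we have $U'-U\ge\eta/2$. Where $f'\neq1$ we have $U'-U\le5\eta/2$. By (b), these two sets are at distance at least $\eta^{1.1}$ from the supports of $n'$ and $n-n^\eta$, respectively. Put $\omega=\Phi e^{-u}$. Property (a) and the Gaussian tail of the heat kernel give

$$I_4\le\langle n,P_r\omega\rangle-\int\omega(1-f')P_rn^\eta+C\Lambda r .$$

Both $\omega$ and $\{t<\tau\}$ are $\mathcal G$-measurable. By (c), the first term has mean zero on that event.

Let $g=P_rGn^\eta$, so that $P_rn^\eta=g-\Delta g$. After integration by parts, the second term equals

$$-\int(1-f')(\omega g+\nabla\omega\cdot\nabla g)+\int\omega f''\,\nabla y\cdot\nabla g. \tag{4.4}$$

By (c), $g(x)$ and $\nabla g(x)$ are sub-Gaussian with variance parameter $O(\eta\log(1/\eta))$. Since $\|\nabla\omega\|_\infty\lesssim r^{-\kappa/2}$, the first integral in (4.4) is $O(\eta^{1/3})$ in $L^1(\mathbb P)$. The second is at most

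$$\tfrac12\mathcal D+\frac C\eta\int1_{\{\eta/2\le U'-U\le3\eta\}}|\nabla g|^2. \tag{4.5}$$

If $\mathbb Ee^{\xi^2/s}\le2$ and an event $A$ has probability $p$, Jensen's inequality gives $\mathbb E[\xi^21_A]\le sp\log(2/p)$. For $\eta=2^{-j}$ put

$$p_j=\frac1T\int_0^T\!\!\int\mathbb P\big(t<\tau,\ \eta/2\le U_t'(x)-U_t(x)\le3\eta\big)\,dx\,dt .$$

By concavity of $p\log(2/p)$, the last term of (4.5), integrated over $\{t<\tau\}$, has mean $O(e_j)$, where $e_j=jp_j\log(2/p_j)$.

A number belongs to at most three of the intervals $[2^{-j-1},3\cdot2^{-j}]$. Hence $\sum_jp_j\le3$. This implies

$$\liminf_{j\to\infty}e_j=0. \tag{4.6}$$

Indeed, suppose that $e_j\ge c>0$ for all large $j$. Then $p_j\ge j^{-2}$ eventually. It follows that $p_j\ge c/(3j\log j)$, which is not summable.

*Step 4: Conclusion.* Integrate (4.3) over $[0,t\wedge\tau]$ and take expectations. The initial term is zero. Let $\eta\to0$ along a sequence given by (4.6). Then $\Phi f\to e^{-U}\psi\,(e^{U'-U}-1)^+\gtrsim(U'-U)^+$, and we obtain

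$$\ell(t)\le C\int_0^t\Big(s^{-\kappa}+\log\frac1\delta\Big)\ell(s)\,ds+C\delta\log\frac1\delta .$$

Gronwall's inequality gives $\ell(t)\lesssim\delta^{1-Ct}\log(1/\delta)$. Letting $\delta\to0$ shows that $\ell=0$ on $[0,1/(2C)]$. The same inequality then applies on the next interval of this length. After finitely many steps, $\ell=0$ on $[0,T]$. □

## 5. Proofs of the main results.

Let $\rho$ be any solution. With an independent white noise $W'$, put $W(g)=\mathcal M_\infty(g)+W'(g1_{D_\infty^c})$. The argument for (3.3) shows that $W$ is a disorder for $\rho$.

Take two solutions with the same initial data, each with a disorder. Realize them with the same $W$, conditionally independently given $W$. Proposition 4, applied in both directions, shows that they coincide. Thus the law of $(\rho,W)$ is unique, which proves Theorem 1.2(i). In particular, two conditionally independent copies of $\rho$ agree. So the law of $\rho$ given $W$ is a point mass, which proves Theorem 1.3(i).

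Functions of $W$ are conditionally independent given $W$. Hence Theorem 1.3(iii) follows from Proposition 4.

Now assume (IC). Proposition 3.2 gives existence. Together with uniqueness, it shows that $(\rho^\varepsilon,W)\to(\rho,W)$ in law. This proves Theorem 1.2(ii).

Finally, $\rho=\mathcal R(W)$ for a measurable map $\mathcal R$, and the law of $W$ does not depend on $\varepsilon$. By Lusin's theorem, $(\rho^\varepsilon,\mathcal R(W))$ converges in law to $(\mathcal R(W),\mathcal R(W))$. Therefore $\rho^\varepsilon\to\mathcal R(W)$ in probability, which is Theorem 1.3(ii). □
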